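# The Resolution Exponent of the Weak Pigeonhole Principle Is 1/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** The weak pigeonhole formula asserts that $m>n$ pigeons fit into $n$ holes without sharing. We prove that its resolution refutations have length $2^{\Omega(\sqrt{n/\log n})}$ for every $m$, even with the functionality and onto axioms. We also give refutations of length $2^{O(\sqrt n)}$ when $m$ is large. The previous bounds were $2^{\Omega(n^{1/3})}$, due to Razborov, and $2^{O(\sqrt{n\log n})}$, due to Buss and Pitassi. The correct exponent of $n$ is therefore $1/2$.

Both of our proofs use products of small gadgets, as does Ben Basat's gadget-amplification framework for the $k$-distinct language. The refutation hashes pigeons into a product of constant-size automata and compresses the product after every block of holes. The adversary in the lower bound is a product of small gadgets, each of which stops most clauses of the refutation. The main new ingredient is a lemma that keeps such a product reliable while an opponent forces its factors to be replaced arbitrarily often.

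## 1. Introduction

For integers $m>n\ge2$, take variables $x_{ij}$ with $i\in[m]$ and $j\in[n]$, and consider the clauses

$$
\begin{array}{lll}
\text{pigeon axioms} & \bigvee_j x_{ij} & \text{for every } i,\\
\text{hole axioms} & \neg x_{ij}\vee\neg x_{i'j} & \text{for } i\ne i',\\
\text{functionality axioms} & \neg x_{ij}\vee\neg x_{ij'} & \text{for } j\ne j',\\
\text{onto axioms} & \bigvee_i x_{ij} & \text{for every } j.
\end{array}
$$

The first two groups form $\mathrm{PHP}^m_n$, the first three form $\mathrm{FPHP}^m_n$, and all four form $\text{onto-FPHP}^m_n$.

A *resolution refutation* is a sequence of clauses ending in the empty clause. Each clause is an axiom, a weakening of an earlier clause, or the resolvent $C\vee D$ of earlier clauses $C\vee x$ and $D\vee\neg x$. We write $\mathsf L(F)$ for the minimum length of a refutation of $F$. Adding axioms cannot increase $\mathsf L$. Logarithms are to base two.

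Let $\mathsf L_n\triangleq\min_m\mathsf L(\mathrm{PHP}^m_n)$. Razborov [15] and Buss and Pitassi [3] proved, respectively, that

$$
2^{\Omega(n^{1/3})}\le \mathsf L_n\le 2^{O(\sqrt{n\log n})}.
$$

Razborov asked for the correct exponent of $n$ between $1/3$ and $1/2$ [14, 15], and Raz asked whether the upper bound can be improved [11]. We answer both questions.

### 1.1 Related work

Haken proved a $2^{\Omega(n)}$ lower bound for $m=n+1$ [7]. His method and its refinements [1] give nothing once $m\ge n^2$. Lower bounds for arbitrary $m$ came first for restricted proofs, in work of Razborov, Wigderson, and Yao [17] and of Pitassi and Raz [10]. Raz then obtained $2^{n^{\Omega(1)}}$ for general resolution [12].

Razborov simplified and strengthened this result with the pseudo-width method [13, 15, 16]. His final theorem is

$$
\mathsf L(\text{onto-FPHP}^m_n)\ge 2^{\Omega(n/\log^2m)}. \tag{1}
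$$

De Rezende, Nordström, Risse, and Sokolov extended the method to sparse graphs [4]. Khaniki, Pich, and Sokolov gave a constructive version that traces a refutation while maintaining a multi-matching [8]. To our knowledge, neither bound on $\mathsf L_n$ has been improved in the literature.

We reuse two parts of the pseudo-width method: the random thresholds of Lemma 8, and the translation of clauses into sets of edges, which goes back to [3]. The automata of Section 2 are streaming algorithms for the missing item problem. Stoeckl's deterministic algorithm for that problem [18] parallels the Buss–Pitassi refutation.

A related construction is Ben Basat's nondeterministic automaton for repetition-free words [2]. He hashes input symbols into a product of small gadgets, records what a partial gadget certifies, and replaces expensive layers by sound shortcuts. The construction of Section 2 resembles this scheme. The lower bound resembles it only in its architecture, namely a product of partially correct gadgets controlled by one evaluation of a generating polynomial. No theorem of [2] is invoked.

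### 1.2 Overview of our results

**Theorem 1 (Main theorem).** *For all $m>n\ge 2$,*

$$
\mathsf L(\text{onto-FPHP}^m_n)\ge 2^{\Omega(\sqrt{n/\log n})}.
$$

*For $m\ge n4^{\lceil\sqrt n\rceil}$, we have $\mathsf L(\mathrm{PHP}^m_n)\le2^{O(\sqrt n)}$. Hence $\log\log \mathsf L_n/\log n\to1/2$, and the same holds for the other two formulas.*

For the basic formula we also obtain the dependence on $m$.

**Theorem 2 (Tradeoff).** *For $m\ge4n$,*

$$
\Omega\!\left(\frac{n}{\log m\,\log n}\right)\le\log\mathsf L(\mathrm{PHP}^m_n)\le O\!\left(\sqrt n+\frac{n}{\log(m/n)}\right).
$$

For $n^2\le m\le2^{\sqrt n}$, the two sides differ by a factor $O(\log n)$.

The lower bound walks from the empty clause toward the axioms while maintaining a falsifying assignment. When a pigeon has lost enough holes, we give it a *guard*, which is a small set of holes that it keeps for as long as it remains in danger.

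Guards compete for holes. The argument behind (1) keeps the number of occupied holes below a margin of about $n/\log m$, and this costs one of the two factors of $\log m$. We allow a constant fraction of the holes to be occupied. We require only that the occupied holes be well spread with respect to the sets that the refutation can name. One lemma about replaceable gadgets both enforces this condition and limits the number of guards.

| Stage | Product of gadgets | Resulting length |
|---|---|---|
| Amplification for the refuter (§2) | Four-color automata, compressed after each block | $2^{O(\sqrt n)}$ |
| Amplification for the adversary (§§3–5) | One guard per endangered pigeon | $2^{\Omega(n/(\log m\log n))}$ |
| Hashing, followed by the same adversary (§6) | One guard per endangered wide clause | $2^{\Omega(\sqrt{n/\log n})}$ |

*Table 1. The three stages. The last one covers all four groups of axioms.*

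We use two standard Chernoff bounds [9]. If $W$ is a sum of independent indicator variables with mean $\mu$, then

$$
\Pr[W\le\mu/2]\le \mathrm e^{-\mu/8},\qquad \Pr[W\ge R]\le2^{-R}\quad\text{for }R\ge6\mu. \tag{2}
$$

## 2. Gadget amplification for the refuter

### 2.1 From automata to refutations

A *certifying automaton* is a deterministic automaton whose input symbols are pigeons. It has layers $0,\dots,n$ and a single state in layer $0$. Every state $v$ carries a nonempty set $I(v)$ of certified pigeons. Every transition $v\xrightarrow{i}v'$ advances one layer and satisfies $I(v')\subseteq I(v)\setminus\{i\}$.

**Lemma 3 (Translation).** *A certifying automaton with $N$ states yields a refutation of $\mathrm{PHP}^m_n$ of length $O(m^2N)$.*

*Proof.* For $v$ in layer $t$, let $C_v\triangleq\bigvee_{i\in I(v),\,j\le t}x_{ij}$. In layer $n$ this is a weakening of a pigeon axiom, and in layer $0$ it is empty.

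Let $v$ lie in layer $j-1$, and suppose that the clauses of its successors have been derived. For $i\in I(v)$, the clause of the $i$-successor weakens to

$$
D_i\triangleq C_v\vee\bigvee_{i'\in I(v)\setminus\{i\}}x_{i'j}.
$$

From $D_i$ and the hole axioms we derive $C_v\vee\neg x_{ij}$ in $O(m)$ steps. Resolving any one $D_i$ against these clauses gives $C_v$. ∎

### 2.2 The product and its compression

Fix $q,T\ge1$ with $qT\ge n$, and number the pigeons $0,\dots,m-1$, where $m=q4^T$. The *level-$t$ address* of pigeon $i$ is $\lfloor i/4^{T-t}\rfloor$. The children of an address $u$ are the addresses $4u,\dots,4u+3$ of the next level.

The local gadget remembers which of four colors it has read, so it has $16$ states. A set $U$ of $q$ level-$t$ addresses defines a hash into $q$ copies of this gadget. A pigeon with address $u\in U$ goes to copy $u$, and its color is the child of $u$ that contains it. All other pigeons are ignored. A product state is thus a set of marked children.

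After $q$ symbols we want to discard the marks and pass to a new hash. For this we need a small family of hashes that is closed under the operation. Define the *spread* of a finite set of integers to be the product of the differences between consecutive elements. Call a $q$-set *compact* if its spread is at most $2^{3q/2}$.

**Lemma 4 (Compression).** *Each level has at most $m2^{4q}$ compact sets. If $U$ is compact and at most $q$ of its children are marked, then the unmarked children contain a compact set.*

*Proof.* There are at most $m$ choices for the least element. The number of difference sequences is at most

$$
\sum_{d_1,\dots,d_{q-1}\ge1}\frac{2^{3q}}{(d_1\cdots d_{q-1})^2}=2^{3q}\zeta(2)^{q-1}\le2^{4q}.
$$

Passing from $U$ to its children multiplies each difference by at most $4$ and inserts differences equal to $1$. Deleting an element either removes a factor or replaces two factors $a,b$ by $a+b\le2ab$. The unmarked children therefore have spread at most $4^q2^q2^{3q/2}=2^{9q/2}$.

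There are at least $3q$ unmarked children. Among three disjoint runs of $q$ consecutive ones, some run has spread at most $2^{3q/2}$. ∎

**Proposition 5 (Amplified refutation).** *If $qT\ge n$ and $m=q4^T$, then $\mathsf L(\mathrm{PHP}^m_n)=O(nm^32^{8q})$.*

*Proof.* Divide the input into blocks of $q$ symbols, numbered from $0$. During block $t$, a state consists of a compact set $U$ of level-$t$ addresses and the children marked in this block. It certifies the pigeons lying in unmarked children. Initially $U=\{0,\dots,q-1\}$.

Delete the last layer of each block. Redirect a transition into that layer to the state $(U',\varnothing)$, where $U'$ is the compact set of unmarked children from Lemma 4. This state certifies the pigeons with address in $U'$, so the shortcut only shrinks the certified set.

Keep layers $0,\dots,n$. Each has at most $m2^{4q}\cdot16^q$ states, and Lemma 3 applies. ∎

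For $m\ge4n$, choose $T=\min\{\lfloor\log_4(m/n)\rfloor,\lceil\sqrt n\rceil\}$ and $q=\lceil n/T\rceil$, and use only $q4^T\le m$ of the pigeons. This proves the upper bounds in Theorems 1 and 2.

## 3. Products with replaceable gadgets

In the lower bound, a gadget is summarized by a *score function* $f:\mathcal T\to\{0,1,2,\dots\}$ on a fixed set of tests. A positive score records that the gadget behaves badly on that test.

For a fixed product of independent random gadgets, a union bound would show that no test has a large total score. Our product is not fixed. An opponent may keep the gadgets that fail on a chosen test and force the others to be redrawn. The next lemma shows that a careful choice of each new gadget defeats this attack. Its exponential weights are in the spirit of Erdős and Selfridge [5].

**Lemma 6 (Replacement).** *Let $|\mathcal T|=N$. Consider a collection of at most $K$ score functions, initially empty, and let $F$ denote its current sum. An opponent repeatedly deletes a function or requests an insertion. With each request, the opponent supplies a distribution on score functions satisfying*

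$$
\mathbb E\big[2^{f(\tau)}\mathbf 1_{f(\tau)\ge1}\big]\le\frac1{2K}\qquad\text{for every }\tau\in\mathcal T. \tag{3}
$$

*The distribution may depend on the entire history. We can choose each inserted function from the support of its distribution so that, at all times,*

$$
\sum_{\tau\in\mathcal T}2^{F(\tau)}\le2N. \tag{4}
$$

*Proof.* When $f$ is inserted, define its *charge* by

$$
\sum_{\tau:\,f(\tau)\ge1}2^{F(\tau)+f(\tau)},
$$

where $F$ is the sum just before the insertion. If (4) holds at that moment, then (3) bounds the expected charge by $N/K$. Choose an outcome whose charge is at most $N/K$.

It remains to show that (4) holds whenever every present function has charge at most $N/K$. A test with $F(\tau)=0$ contributes $1$. For any other test, let $f$ be the youngest present function with $f(\tau)\ge1$. Every other present function that is positive at $\tau$ was already present when $f$ was inserted. Hence $2^{F(\tau)}$ is at most the $\tau$-term in the charge of $f$. Summing over the tests gives at most $N+K\cdot N/K=2N$. ∎

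## 4. The guarding game

### 4.1 Boards and moves

An *edge* is a pair $(i,j)\in[m]\times[n]$ with pigeon $i$ and hole $j$. A *board* with parameters $r,\delta$ consists of:

- a family of edge sets called *bundles*;
- a family of edge sets called *positions*, which includes $\varnothing$;
- a set $X(Z)$ of *unusable* edges for every position $Z$.

We require two properties.

- **(B1)** Every bundle has at least $r$ edges, has pairwise distinct holes, and is contained in some position.
- **(B2)** Let $A$ be a bundle, let $Z,Z^*$ be positions, and let $D=(A\cap Z^*)\setminus Z$. If $|D|\ge\delta$, then $|D\setminus X(Z)|\ge|D|/2$.

The state of the game is a position $Z$ and a set $\sigma$ of *held* edges. Both are initially empty. A round has two moves.

1. Prover chooses a position $Z'$ and an edge set $Y$. The position must be disjoint from $\sigma$. Every bundle $A$ must satisfy $|A\cap Z'|\le|A\cap Z|+1$ and $|A\cap Y|\le\delta/8$.
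2. Adversary chooses a set $\sigma'$ of edges with pairwise distinct holes. Each edge of $\sigma'\setminus\sigma$ must belong to a bundle and lie outside $Z'\cup X(Z')\cup Y$.

The new state is $(Z',\sigma')$. The rules ensure that held edges never lie in the current position. Prover wins upon choosing a position that contains a bundle.

**Theorem 7 (Guarding theorem).** *Let $s\ge1$ be an integer. Suppose that a board has at most $2^s$ positions and at most $M$ bundles, where $1\le M\le2^s$. Put $L\triangleq\lceil\log M\rceil+1$ and $\lambda\triangleq\lceil\log(800s)\rceil$. If $r\le n$ and $\delta$ is a multiple of $8$ with*

$$
10^6\,s\lambda\,\frac nr\le\delta\le\frac r{2(L+1)}, \tag{5}
$$

*then Adversary has a strategy against which Prover never wins.*

### 4.2 Random thresholds

Give each bundle $A$ a threshold $t_A$. We call $A$ *active* at $Z$ if $|A\cap Z|\ge t_A$, and *critical* at $Z$ if $|A\cap Z|\ge t_A+\delta$. The following is a form of Razborov's filter lemma [13, 15].

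**Lemma 8 (Filter).** *There are thresholds $t_A\in\{\delta,2\delta,\dots,L\delta\}$ such that every position has either at least $8s$ critical bundles or at most $200s$ active bundles.*

*Proof.* Choose the thresholds independently, with $\Pr[t_A\le\ell\delta]=2^{\ell-L}$ for $1\le\ell\le L$. At a fixed position,

$$
\Pr[A\text{ is active}]\le2\Pr[A\text{ is critical}]+2^{1-L}.
$$

Let $\mu$ be the expected number of critical bundles. Since $M2^{1-L}\le1$, the expected number of active bundles is at most $2\mu+1$.

If $\mu\ge16s$, then by (2) there are fewer than $8s$ critical bundles with probability at most $\mathrm e^{-2s}$. Otherwise $2\mu+1\le33s$, and there are more than $200s$ active bundles with probability at most $2^{-200s}$. A union bound over the positions finishes the proof. ∎

### 4.3 The product of guards

*Proof of Theorem 7.* Fix thresholds from Lemma 8, and put $K\triangleq200s$ and $h\triangleq216\lambda$. By (5), we have $t_A\le r/2$ and $\delta\le r/4$.

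Adversary maintains one guard for each active bundle $A$. The guard is a nonempty set $B\subseteq A$ of at most

$$
g_A\triangleq\lceil8\lambda|A|/\delta\rceil\le9\lambda|A|/\delta
$$

edges, and it stays unchanged while $A$ remains active. Different guards use different holes, and $\sigma$ is their union. We will show that there are never more than $K$ guards.

**Step 1: define the tests.** There are two kinds.

- Every position $Z^*$ is a test. The guard $B$ of $A$ scores $1$ if $A$ is critical at $Z^*$ and $B\cap Z^*=\varnothing$. Otherwise it scores $0$.
- Every triple $(A,Z,Z^*)$ for which $D=(A\cap Z^*)\setminus Z$ has at least $\delta$ edges is a test. By (B2), we may fix $\delta/2$ edges of $D\setminus X(Z)$. Let $G(A,Z,Z^*)$ be the set of their holes, which we call a *gap*. Any guard that uses exactly $u$ holes of this gap scores $\lfloor u/h\rfloor$.

There are $N\le2^s+2^{3s}\le2^{3s+1}$ tests. Guards will be chosen through Lemma 6. Consequently, every test always has total score

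$$
F(\tau)\le\log(2N)\le5s. \tag{6}
$$

We use (6) for the guards already present in order to verify (3) for the next one.

**Step 2: bound the occupied holes.** Let $O$ be the set of holes used by the present guards, of which there are at most $K$. Since $|A|\le n$, inequality (5) gives

$$
|O|\le K\cdot9\lambda n/\delta\le r/32. \tag{7}
$$

A guard with score $a$ on a gap uses fewer than $h(a+1)$ of its holes. By (6), every gap $G$ therefore satisfies

$$
|O\cap G|\le h(K+5s)=44280\,s\lambda\le\delta/4. \tag{8}
$$

**Step 3: draw a new guard.** Suppose that Prover has just played $(Z,Y)$ and that $A$ has just become active. Intersections grow by at most one per round, so $|A\cap Z|=t_A\le|A|/2$.

Let $V$ consist of the edges of $A$ that lie outside $Z\cup X(Z)\cup Y$ and whose holes are not in $O$. Apply (B2) with a position $Z^*\supseteq A$. It shows that at least $|A|/4$ edges of $A$ lie outside $Z\cup X(Z)$. Together with (7), this gives

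$$
|V|\ge|A|/4-\delta/8-r/32\ge|A|/8.
$$

Draw $g_A$ edges independently and uniformly from $V$, and let $B$ be the set of edges drawn.

**Step 4: verify (3).** First consider a position test $Z^*$. If $A$ is not critical at $Z^*$, the score is zero. Otherwise $|(A\cap Z^*)\setminus Z|\ge\delta$, so the gap $G(A,Z,Z^*)$ exists.

Of the $\delta/2$ edges defining this gap, at most $\delta/4$ have occupied holes by (8), and at most $\delta/8$ lie in $Y$. Thus $|V\cap Z^*|\ge\delta/8$, and

$$
\Pr[B\cap Z^*=\varnothing]\le\exp\!\Big(-\frac{g_A\delta}{8|A|}\Big)\le2^{-\lambda}\le\frac1{4K}.
$$

This is (3) for the test $Z^*$.

Next consider a test with gap $G$. The edges of $V$ have distinct holes, so the expected number of draws with hole in $G$ is at most

$$
g_A\,\frac{\delta/2}{|A|/8}\le36\lambda=h/6.
$$

By (2), the score is at least $a\ge1$ with probability at most $2^{-ah}$. The left side of (3) is therefore at most

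$$
\sum_{a\ge1}2^{a-ah}\le2^{2-h}\le\frac1{2K}.
$$

Hence Lemma 6 supplies a suitable guard.

**Step 5: answer a move.** No bundle is active at the initial position. Suppose that Prover moves from $Z$ to $Z'$.

A bundle contained in $Z'$ would have at least $r-1$ edges in $Z$. It would be active at $Z$, and its guard would meet $Z'$, contrary to the rules. So Prover has not won.

Every bundle that is critical at $Z'$ was active at $Z$. Its guard is disjoint from $Z'$ and hence scores $1$ on the test $Z'$. By (6), there are at most $5s<8s$ such bundles. Lemma 8 now shows that at most $K$ bundles are active at $Z'$.

Adversary deletes the guards of the bundles that are no longer active. It then inserts guards for the newly active bundles one at a time, following Steps 3 and 4. The number of guards never exceeds $K$, and the resulting move is legal. ∎

## 5. First use: the basic pigeonhole principle

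We identify an edge set with the assignment that makes exactly those variables true. For a clause $C$, let $\mathrm{Pos}(C)$ and $\mathrm{Neg}(C)$ be the edges of its positive and negative literals.

If $C$ is not an axiom, then an assignment falsifying $C$ also falsifies one of its premises. That premise has at most one literal outside $C$.

*Proof of the lower bound in Theorem 2.* Take a refutation of length $S$, and put $s=\lceil\log S\rceil$. Set to zero the variables of every pigeon whose pigeon axiom is unused. This can only decrease $m$, so we may assume that all pigeon axioms occur and that $m\le S$.

The bundles are the rows $\{i\}\times[n]$, and $r=n$. The positions are the sets

$$
Z(C)\triangleq\mathrm{Pos}(C)\cup\{(i',j):(i,j)\in\mathrm{Neg}(C),\ i'\ne i\}
$$

for the clauses $C$ of the refutation. All sets $X(Z)$ are empty, so (B1) and (B2) hold.

Let $M=m$, and let $\delta$ be the largest multiple of $8$ allowed by the right side of (5). If $s\le cn/(\log m\log n)$ for a sufficiently small constant $c$, then the left side of (5) also holds. We derive a contradiction from Adversary's strategy.

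Start at the empty clause. At a clause $C$, we maintain the game state $(Z(C),\sigma)$ and the following invariant: the set $\alpha=\sigma\cup\mathrm{Neg}(C)$ has at most one edge per hole and falsifies $C$.

The clause $C$ is not a hole axiom, because $\alpha$ falsifies it. It is not a pigeon axiom, because Prover has not won. Hence $\alpha$ falsifies a premise $C'$.

Since $\alpha$ has at most one edge per hole, it is disjoint from $Z(C')$. Moreover, all edges of $Z(C')\setminus Z(C)$ share one hole. Thus $(Z(C'),\varnothing)$ is a legal move.

Adversary's answer $\sigma'$ is disjoint from $Z(C')$, and $\mathrm{Neg}(C')\subseteq\alpha$. It follows that $\sigma'\cup\mathrm{Neg}(C')$ has at most one edge per hole and falsifies $C'$.

We can therefore pass to an earlier clause forever, which is impossible. ∎

## 6. Second use: functionality and onto axioms

With functionality axioms, a pigeon cannot hold several holes. We therefore build each bundle from many pigeons of one wide clause. A hash gives every pigeon a single designated hole, so that the union of the guards is a matching.

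Put $p\triangleq\lfloor n/1100\rfloor$. For a map $\gamma:[m]\to H\subseteq[n]$, let $\Gamma\triangleq\{(i,\gamma(i)):i\in[m]\}$. For $Q\subseteq[m]$, define

$$
\Gamma_Q\triangleq\{(i,\gamma(i)):i\in Q\text{ and }\gamma(i')\ne\gamma(i)\text{ for all }i'\in Q\setminus\{i\}\}.
$$

The next lemma is proved in Appendix A.

**Lemma 9 (Few collisions).** *Let $|H|\ge n/8$, $|Q|\le2p$, $E\subseteq Q\times H$, and $\delta>0$. Put $\mu=|E|/|H|$, and choose $\gamma$ uniformly. With probability at least $1-2^{1-\delta/72}$,*

$$
\max\{\mu,|E\cap\Gamma|\}\ge\delta\quad\Longrightarrow\quad|E\cap\Gamma_Q|\ge\max\{\mu/4,\ |E\cap\Gamma|/2\}.
$$

*Proof of the lower bound in Theorem 1.* We may assume that $n$ is large. For $m<n^3$, the claim follows from (1), so let $m\ge n^3$.

Suppose that $\text{onto-FPHP}^m_n$ has a refutation of length $S$. Put $s=\lceil\log\max\{S,n^3\}\rceil$, and assume that $s\le c\sqrt{n/\log n}$ for a sufficiently small constant $c$. By zeroing pigeons whose pigeon axioms are unused, we may arrange that $n^3\le m\le2^s$.

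**Step 1: restrict the refutation.** We use a random restriction in the style of [1]. Process the holes in order. With probability $1/2$, match the current hole to a uniformly random unused pigeon. Set the matched variables to one and the other variables in their rows and columns to zero.

Suppose that at least $m/2$ variables of some hole occur positively in a clause. Whatever happened earlier, processing that hole satisfies the clause with probability at least $1/5$. A clause with $4s$ such holes therefore survives with probability at most $(4/5)^{4s}<0.41^s$. Hence some restriction satisfies all such clauses and leaves at least $n/3$ holes.

Apply this restriction, and let $m,n$ denote the new parameters. We still have $n^3\le m\le2^s$, and $c$ changes by at most a constant factor.

Call a hole *crowded* in $C$ if at least $2m/3$ of its variables occur positively in $C$. Every remaining clause has at most $4s$ crowded holes.

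**Step 2: split the holes.** In this section, define

$$
Z(C)\triangleq\mathrm{Pos}(C)\cup\{(i,j'):(i,j)\in\mathrm{Neg}(C),\ j'\ne j\}.
$$

A matching that falsifies $C$ is disjoint from $Z(C)$.

Let $Z_i(C)$ be the set of holes $j$ with $(i,j)\in Z(C)$. Pigeon $i$ is *exposed* in $C$ if $|Z_i(C)|\ge n/2$. Let $P(C)$ be the set of exposed pigeons, which depends only on $Z(C)$. A clause is *narrow* if $|P(C)|\le p$, and *full* if $|P(C)|=p$.

Choose a partition $[n]=H_1\cup H_2$ with the following property.

- **(H1)** Let $R$ be $[n]$, a set $Z_i(C)$, or the complement of such a set. If $|R|\ge n/3$, then $R$ has at least $n/8$ holes in each part.

By Hoeffding's inequality, a uniform partition fails on one set with probability at most $2\mathrm e^{-n/288}$. There are at most $2^{2s+2}$ sets, so a suitable partition exists.

**Step 3: choose the hash.** Put $r=\lfloor p/32\rfloor$, $M=2^s$, and $L=s+1$. Let $\delta$ be the largest multiple of $8$ not exceeding $r/(2(L+1))$. Then $\delta=\Theta(n/s)$ and $n/r=O(1)$, so (5) holds when $c$ is small enough.

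Choose $\gamma:[m]\to H_2$ with two properties.

- **(H2)** For every full clause $C_0$ and all narrow clauses $C,C^*$, the implication in Lemma 9 holds for
$$
Q=P(C_0)\cup P(C),\qquad E=\big((Z(C_0)\cap Z(C^*))\setminus Z(C)\big)\cap\big(P(C_0)\times H_2\big).
$$
- **(H3)** Let $C$ be a clause and let $j\in H_2$. If at least $m/4$ pigeons $i$ have $(i,j)\notin\mathrm{Pos}(C)$, then more than $n$ of them have $\gamma(i)=j$.

For uniform $\gamma$, property (H2) fails with probability at most $2^{3s+1-\delta/72}$. Each count in (H3) has mean at least $n^2/4$, so by (2) that property fails with probability at most $n2^s\mathrm e^{-n^2/32}$. The sum of these probabilities is less than one.

**Step 4: build the board.** The positions are the sets $Z(C)$ for narrow clauses $C$. Each full clause $C_0$ contributes the bundle

$$
A(C_0)\triangleq\Gamma_{P(C_0)}\cap Z(C_0).
$$

The unusable edges are

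$$
X(Z(C))\triangleq\{(i,\gamma(i)):\gamma(i)=\gamma(i')\text{ for some }i'\in P(C)\setminus\{i\}\}.
$$

Every bundle is a matching contained in a position. To bound its size, apply (H2) with $C$ empty and $C^*=C_0$. By (H1), we have $\mu\ge p/8\ge\delta$. Hence $|A(C_0)|\ge p/32\ge r$, which proves (B1).

For (B2), let $D=(A(C_0)\cap Z(C^*))\setminus Z(C)$, and take $Q,E$ as in (H2). The definitions give

$$
D\subseteq E\cap\Gamma\qquad\text{and}\qquad E\cap\Gamma_Q\subseteq D\setminus X(Z(C)).
$$

If $|D|\ge\delta$, then (H2) yields $|D\setminus X(Z(C))|\ge|E\cap\Gamma|/2\ge|D|/2$. Thus Theorem 7 applies.

**Step 5: find a falsified premise.** We walk through clauses $C$ with $|P(C)|<p$, starting from the empty clause. We maintain the game state $(Z(C),\sigma)$ and a matching $\alpha$, initially empty, such that:

- **(I1)** $\sigma\subseteq\alpha$ and $\alpha\cap Z(C)=\varnothing$;
- **(I2)** $\alpha$ covers every exposed pigeon and every crowded hole of $C$;
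- **(I3)** every edge of $\alpha\setminus\sigma$ covers an exposed pigeon or a crowded hole of $C$;
- **(I4)** every edge of $\alpha$ with hole in $H_2$ belongs to $\Gamma$.

These conditions imply that $\alpha$ falsifies $C$. Positive literals are false by (I1). If $\neg x_{ij}$ occurs in $C$, then $i$ is exposed and hence matched, and (I1) forces its hole to be $j$.

Every matching satisfies the hole and functionality axioms. If $C$ were a pigeon or onto axiom, then (I2) would make it true. So $C$ is not an axiom, and $\alpha$ falsifies a premise $C'$. In particular, $\alpha\cap Z(C')=\varnothing$.

If $C'$ has a literal outside $C$, let $x_{i_0j_0}$ be its variable. All edges of $Z(C')\setminus Z(C)$ have pigeon $i_0$. Only $i_0$ can become exposed, and only $j_0$ can become crowded. Therefore $C'$ is narrow.

**Step 6: extend the matching.** Suppose that $i_0$ is exposed in $C'$ but unmatched. Then it was not exposed in $C$. The new literal is positive, since a false negative literal would make $i_0$ matched. Hence $|Z_{i_0}(C')|<n/2+1$.

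By (H1), at least $n/8$ holes of $H_1$ lie outside $Z_{i_0}(C')$. Since $\sigma\subseteq\Gamma$, condition (I3) shows that at most $p+4s<n/8$ holes of $H_1$ are occupied. Match $i_0$ to a free hole of $H_1\setminus Z_{i_0}(C')$.

Next suppose that $j_0$ is crowded in $C'$ and still unmatched. It was not crowded in $C$, so at least $m/4$ pigeons $i$ have $(i,j_0)\notin\mathrm{Pos}(C')$. Choose an unmatched one, with $\gamma(i)=j_0$ if $j_0\in H_2$. This is possible by (H3), because at most $n$ pigeons are matched. An unmatched pigeon has no negative literal in $C'$, so $(i,j_0)\notin Z(C')$. Add this edge.

Call the resulting matching $\beta$. It contains $\sigma$, avoids $Z(C')$, satisfies (I4), and covers all exposed pigeons and crowded holes of $C'$.

**Step 7: play one round.** Let $\beta_0$ consist of the at most $4s$ edges of $\beta$ at crowded holes of $C'$. Let $Y$ consist of the edges sharing a pigeon or a hole with an edge of $\beta_0$.

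Each bundle $A$ is a matching, so $|A\cap Y|\le8s\le\delta/8$. For the same reason, $A$ has at most one edge in $Z(C')\setminus Z(C)$. Thus $(Z(C'),Y)$ is a legal move. Prover does not win, so $C'$ is not full, and $|P(C')|<p$.

Let $\sigma'$ be Adversary's answer. It is a matching, because it lies in $\Gamma$ and has distinct holes. Define

$$
\alpha'\triangleq\sigma'\cup\beta_0\cup\{(i,j)\in\beta:i\in P(C')\text{ and }i\text{ is not covered by }\sigma'\}.
$$

We check that $\alpha'$ is a matching. Its edges outside $\sigma'\setminus\sigma$ all lie in $\beta$. A conflict must therefore involve a new edge $(i,\gamma(i))\in\sigma'\setminus\sigma$ and an edge $(i',j)\in\alpha'\setminus\sigma'$.

The second edge is not in $\beta_0$, because the new edge avoids $Y$. Hence $i'\in P(C')$ and $i'\ne i$, so a conflict requires $j=\gamma(i)$. By (I4) for $\beta$, we then have $\gamma(i')=\gamma(i)$. This puts the new edge in $X(Z(C'))$, contrary to the rules.

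Conditions (I1)–(I4) for $C',\sigma',\alpha'$ now follow from the definition of $\alpha'$. The walk passes to an earlier clause forever, a contradiction. ∎

## 7. Discussion

We have shown that

$$
\Omega\big(\sqrt{n/\log n}\big)\le\log\mathsf L_n\le O(\sqrt n),
$$

with or without the functionality and onto axioms. This determines the exponent and leaves a factor $\sqrt{\log n}$ open. The loss comes from condition (3). A guard must fail on each test with probability $O(1/K)$, which makes it larger by a factor $\Theta(\log K)$ than a guard with constant failure probability.

A second question is whether the lower bound of Theorem 2 extends to the functional formulas. Section 6 uses one bundle per full clause, so the number of threshold levels depends on the length of the refutation and not on $m$. For those formulas, (1) remains the stronger bound when $\log m$ is well below $n^{1/4}$.

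## Appendix A. Proof of Lemma 9

Let $W=|E\cap\Gamma|$. It is a sum of independent indicator variables, one per pigeon, with mean $\mu$. If $\mu\le\delta/6$, then by (2) the premise of the implication holds with probability at most $2^{-\delta}$. We may therefore assume that $\mu>\delta/6$, in which case

$$
\Pr[W\le\mu/2]\le \mathrm e^{-\delta/48}\le2^{-\delta/72}.
$$

A *clash* is an ordered pair $(i,i')$ of distinct pigeons of $Q$ with $(i,\gamma(i))\in E$ and $\gamma(i')=\gamma(i)$. The expected number $\nu$ of clashes satisfies

$$
\nu\le\mu\cdot\frac{2p}{|H|}\le\frac{16\mu}{1100}.
$$

Let $W'=|(E\cap\Gamma)\setminus\Gamma_Q|$. Consider a hole that receives $t\ge2$ pigeons of $Q$, of which $a$ arrive along edges of $E$. It contributes $a$ to $W'$. It also supports $\min\{a,\lfloor t/2\rfloor\}\ge a/3$ clashes on pairwise disjoint pigeons. Hence $W'\ge\mu/4$ implies that there are $k=\lceil\mu/12\rceil$ pairwise disjoint clashes.

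Clashes on disjoint pigeons are independent events. Summing over all $k$-sets of disjoint pairs, as in the Erdős–Tetali argument [6], gives

$$
\Pr[W'\ge\mu/4]\le\frac{\nu^k}{k!}\le\Big(\frac{\mathrm e\nu}{k}\Big)^k\le\Big(\frac{192\,\mathrm e}{1100}\Big)^k\le2^{-k}\le2^{-\delta/72}.
$$

Outside the two exceptional events, $W>\mu/2$ and $W'<\mu/4$. Therefore

$$
|E\cap\Gamma_Q|=W-W'\ge\max\{\mu/4,\ W/2\}.\qquad∎
$$
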